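\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Degenerate linear inequalities in primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

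\begin{document}
\begin{abstract}
We prove analogues of Chen's theorem and of the Maynard--Tao theorem for linear inequalities with irrational coefficients. For every irrational $\alpha>0$ and every real $\beta$ there are infinitely many primes $p$ for which $\lfloor\alpha p+\beta\rfloor$ has at most two prime factors; the best previous bound, due to Harman in 1984, was three. The proof rests on a new Bombieri--Vinogradov theorem for this sequence, with exponent $1/2$ for well-factorable weights. We also show that, for every $m$, some purely irrational system of $m$ inequalities with algebraic coefficients has infinitely many solutions in only $m+1$ primes. As an application, for a positive proportion of the integers $n$ there are infinitely many primes $p$ for which $\lfloor p\sqrt n\rfloor$ is prime.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

What can be proved about a linear system in the primes depends on how many variables it has. For $m$ equations with integer coefficients, the work of Green, Tao and Ziegler \cite{GT,GTZ} gives an asymptotic formula when there are at least $m+2$ variables and the system is non-degenerate. Walker obtained the corresponding result for inequalities.

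\begin{Theorem}[Walker, \cite{Wa}]\label{walker}
Let $d\ge m+2$, and let $L$ be a real $m$-by-$d$ matrix of rank $m$ with algebraic entries. Assume that $L$ is \emph{purely irrational}, meaning that its row space contains no non-zero integer vector, and \emph{non-degenerate}, meaning that every non-zero vector in its row space has at least three non-zero coordinates. Then, for fixed $\varepsilon>0$ and for $\mathbf v=O(N)$, the number of vectors of primes $\mathbf p\in[1,N]^d$ with $\|L\mathbf p+\mathbf v\|_\infty\le\varepsilon$ is
\[(\log N)^{-d}\big(\operatorname{vol}\{\mathbf x\in[0,N]^d:\|L\mathbf x+\mathbf v\|_\infty\le\varepsilon\}+o(N^{d-m})\big).\]
\end{Theorem}

This paper concerns the degenerate systems, which include all those with $d=m+1$. The basic example is
\begin{equation}\label{binary}
|\alpha p+\beta-p'|\le\varepsilon,
\end{equation}
with $\alpha>0$ irrational. It is the counterpart of the twin prime problem. Erd\H{o}s asked whether $\lfloor\alpha p\rfloor$ is prime for infinitely many primes $p$ whenever $\alpha>1$ is irrational (see \cite[Problem 972]{Bl}, and also \cite[Conjecture 1]{LP}). Results for almost all $\alpha$ were proved by Harman \cite{Ha88} and by Li and Pan \cite{LP}, but these say nothing about algebraic coefficients.

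There are two well-known approximations to the twin prime conjecture. One is Chen's theorem \cite{Ch} that $p+2=P_2$ infinitely often, where $P_r$ denotes a positive integer with at most $r$ prime factors, counted with multiplicity. The other is the existence of bounded gaps between primes, due to Zhang \cite{Zh} and, in a stronger form, to Maynard \cite{Ma} and Tao. We shall prove an irrational analogue of each.

The first problem has been studied for fifty years. Vaughan \cite{Va} solved \eqref{binary} with a $P_4$ in place of $p'$, and Harman reduced this to a $P_3$.

\begin{Theorem}[Harman, \cite{Ha84}]
If $\alpha>0$ is irrational and $\beta$ is real, then the inequality $|\alpha p+\beta-P_3|<p^{-1/300}$ has infinitely many solutions.
\end{Theorem}

\noindent The exponent was improved to $1/131$ by Yang \cite{Ya} and to $0.09$ by Matom\"aki and Zuniga-Alterman \cite{MZ}. The latter authors single out the replacement of $P_3$ by $P_2$, with any positive exponent, as the result most wanted in this problem. Our main theorem provides it.

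\begin{Theorem}[Main theorem]\label{chen}
There is an absolute constant $\tau>0$ with the following property. Let $\alpha>0$ be irrational and let $C>0$. Then there are infinitely many natural numbers $N$ such that, for every interval $J\subset[-C,C]$ of length $|J|\ge N^{-\tau}$,
\[\#\{(p,P_2):N<p\le 2N,\ P_2-\alpha p\in J\}\ge 0.08\,\frac{|J|N}{(\log N)^2}.\]
If $\alpha$ is algebraic, this holds for all sufficiently large $N$.
\end{Theorem}

\noindent In particular, for every irrational $\alpha>0$ and every real $\beta$, each of
\[|\alpha p+\beta-P_2|<p^{-\tau/2}\qquad\text{and}\qquad\lfloor\alpha p+\beta\rfloor=P_2\]
has infinitely many solutions.

The papers just cited work with a level of distribution of at most $N^{1/3}$ for the sequence $\lfloor\alpha p+\beta\rfloor$. We raise the exponent to $1/2$. Recall that a function $\lambda$ is \emph{well-factorable of level $Q$} if, whenever $Q=Q_1Q_2$ with $Q_1,Q_2\ge1$, it is the Dirichlet convolution of two $1$-bounded functions supported on $[1,Q_1]$ and $[1,Q_2]$.

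\begin{Theorem}[Bombieri--Vinogradov on an irrational line]\label{bvsimple}
Let $\alpha>0$ be irrational, let $\beta$ be real, and let $0<\eta<1/100$. There is an infinite set of natural numbers $N$, depending only on $\alpha$ and equal to $\mathbb N$ if $\alpha$ is algebraic, for which
\[\sum_d\lambda(d)\sum_{N<p\le2N}(\log p)\Big(1_{d\mid\lfloor\alpha p+\beta\rfloor}-\frac1d\Big)\ll_{\alpha,\beta,\eta}N^{1-\eta/50}\]
for all well-factorable $\lambda$ of level $N^{1/2-2\eta}$.
\end{Theorem}

\noindent A more flexible version is Theorem \ref{bv} below.

We turn to systems in which every variable is prime. Here we need a mild diophantine condition.

\begin{Definition}[Finite uniform type]\label{type}
A vector $\ba\in\R^k$ has \emph{finite uniform type} if there is an $A\ge1$, and there are arbitrarily large $X$, such that $|\bh\cdot\ba|\ge X^{-A}$ for all $\bh\in\Z^k$ with $0<\|\bh\|_\infty\le X$.
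\end{Definition}

\noindent By Liouville's inequality this holds if the coordinates of $\ba$ are algebraic and linearly independent over $\mathbb Q$. It also holds for $(1,\alpha,\dots,\alpha^{k-1})$, with $A=2k$, for every transcendental real $\alpha$. This follows from the bound $\widehat w_n(\alpha)\le2n-1$ of Davenport and Schmidt \cite{DS} for the uniform exponent of polynomial approximation.

\begin{Theorem}[$m$ inequalities in $m+1$ primes]\label{maynard}
For each $m\ge1$ there is a $k\ll e^{6m}$, with $k=5511$ when $m=1$, for which the following holds. Let $\ba\in(0,\infty)^k$ have finite uniform type, and let $\beta_1,\dots,\beta_k$ be real. Then there exist $\tau>0$ and a set $\mathcal S\subset\{1,\dots,k\}$ of size $m+1$ such that the system
\[|p_i-\alpha_it-\beta_i|\le t^{-\tau}\qquad(i\in\mathcal S)\]
is soluble in primes for arbitrarily large real $t$.
\end{Theorem}

\noindent Eliminating $t$ leaves a purely irrational system of $m$ inequalities in $m+1$ primes, whose matrix is algebraic if $\ba$ is. For the question of Erd\H{o}s we obtain the following.

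\begin{Corollary}\label{erdos}
Let $\mathcal G$ be the set of $\alpha>0$ for which $\lfloor\alpha p\rfloor$ is prime for infinitely many primes $p$.
\begin{enumerate}
\item The squarefree integers $n$ with $\sqrt n\in\mathcal G$ have positive lower density.
\item For every transcendental $\alpha>0$, one of $\alpha,\alpha^2,\dots,\alpha^{5510}$ lies in $\mathcal G$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Apply Theorem \ref{maynard} with $m=1$, $k=5511$ and $\beta_i=-\sigma i\alpha_i$, where $0<\sigma<1/(k\max_j\alpha_j)$. If $\mathcal S=\{i,j\}$ with $i<j$, then along the solutions $(\alpha_j/\alpha_i)p_i-p_j\to\sigma(j-i)\alpha_j\in(0,1)$. So for every $\ba\in(0,\infty)^k$ of finite uniform type, some ratio $\alpha_j/\alpha_i$ with $i<j$ lies in $\mathcal G$. Taking $\alpha_i=\alpha^{i-1}$ gives (2).

Suppose that the set $\mathcal B$ in (1) has lower density zero. We choose pairwise coprime squarefree integers $a_1,\dots,a_k>1$, in turn, so that no product $a_{i+1}\cdots a_j$ lies in $\mathcal B$. To see that this is possible, let $a=a_1\cdots a_{j-1}$. There are $\gg_aY$ squarefree candidates $a_j\le Y/a$ coprime to $a$. At most $k\,\#(\mathcal B\cap[1,Y])$ of them are excluded, and this is $o(Y)$ along a sequence of $Y$. The numbers $\alpha_i=\sqrt{a_1\cdots a_i}$ are algebraic and linearly independent over $\mathbb Q$, and they contradict the previous paragraph.
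\end{proof}

\begin{Remark}
To our knowledge, $\mathcal G$ was not previously known to contain any algebraic irrational. Baker and Zhao \cite{BZ}, and Chua, Park and Smith \cite{CPS}, applied Maynard's sieve to find bounded gaps between primes in a single Beatty sequence. There the ratio of the primes found tends to $1$, whereas here it tends to an irrational number.
\end{Remark}

\begin{Remark}
We do not solve \eqref{binary} in two primes for any one named algebraic $\alpha$. As with bounded gaps, the set $\mathcal S$ comes from the pigeonhole principle. Also, the shift in Theorem \ref{chen} must be bounded, so we do not obtain an analogue of the Goldbach form of Chen's theorem. We have not tried to optimise any of the constants.
\end{Remark}

\section{The structure of the argument}

The sieves that we use are those of Chen and of Maynard and Tao. The new work lies in the distribution estimates.

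The main task is to count solutions of $\alpha mn=rsl+O(1)$ with $mn\asymp N$, where $m,n,r,s$ carry arbitrary weights and $rs$ is the modulus. As in the dispersion arguments of Bombieri, Friedlander and Iwaniec \cite{BFI}, we factor the modulus so that $r$ is a little smaller than $m$, and we use Cauchy--Schwarz to remove the weights on $n$ and $r$. In the rational problem this leads to Kloosterman sums. We argue differently. Write the relation as
\[\frac{\alpha n}{r}\approx t\approx\frac{sl}{m}.\]
The unweighted points $\alpha n/r$ form a set of period $\alpha$, while the function of $t$ attached to a pair $s,s'$ has period $ss'$. Since $\alpha$ is irrational, the two interact through only a small proportion of their Fourier modes. To profit from this we need to know that the second function does not concentrate when it is folded modulo $\alpha$. An upper bound suffices for this, and on average over $s$ and $s'$ it follows from the divisor bound. The argument is carried out in Section \ref{secbilinear}, and Theorem \ref{bvsimple} is deduced in Section \ref{sechalf}.

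For Theorem \ref{maynard} we need a level of distribution that does not deteriorate as $k$ grows, although the diophantine information about $\ba$ does deteriorate. We bound the error in a lattice point count by the number of lattice points in a slightly smaller box (Section \ref{secline}). The divisor bound then disposes of the moduli, and $\ba$ affects only the size of the power saving. This gives the exponent $1/3$ in every dimension (Section \ref{secmany}). Sections \ref{secchen} and \ref{secmaynard} contain the two sieve arguments.

\part{Preliminaries}

\section{Notation and conventions}

Throughout, $N$ is large and $0<\eta<1/100$ is fixed. We write $X\lesssim Y$ for $|X|\le N^{o(1)}Y$, so that a non-zero integer of size $N^{O(1)}$ has $\lesssim1$ divisors. The symbols $a_m,b_n,u_r,v_s$ denote complex coefficients that are uniformly $\lesssim1$. We write $m\sim M$ for $M\le m<2M$, and $\Pi(z)=\prod_{p<z}p$. As usual $e(x)=e^{2\pi ix}$ and $\widehat W(u)=\int W(t)e(-ut)\,dt$. For a number or vector $x$, $\|x\|$ is its distance from the nearest integer point in the supremum norm.

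We fix a constant $C$, enlarging it when necessary. A \emph{window} is an interval $J\subset[-C,C]$, and a \emph{range} is an interval $I\subset[N/C,CN]$. Implied constants and $o(1)$ terms may depend on $C$, $\eta$ and the slopes under discussion, but are uniform in windows and ranges.

Given slopes $\bt\in(0,\infty)^\ell$, windows $J_1,\dots,J_\ell$ and $\bd\in\mathbb N^\ell$, put $|\bd|=d_1\cdots d_\ell$ and
\[A_\bd(x)=\#\{\by\in\Z^\ell:d_j\mid y_j,\ y_j-\theta_jx\in J_j\text{ for all }j\},\qquad \Delta_\bd(x)=A_\bd(x)-\varrho_\bd,\]
where $\varrho_\bd=\prod_j|J_j|/d_j$. For a single slope $\alpha$ and a single window $J$ we write $\Delta_d(x)$. The divisor bound gives
\begin{equation}\label{trivial}
\sum_{|\bd|\le N}\big(A_\bd(x)+\varrho_\bd\big)\lesssim1\qquad(x\asymp N).
\end{equation}

\section{Points near a line}\label{secline}

\begin{Definition}[Regular scales]
An infinite set of natural numbers is \emph{regular} for an irrational $\alpha>0$ if, as $N\to\infty$ through the set,
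\[\min_{(x,y)\in\Z^2\setminus\{\mathbf 0\}}\max\big(|x|/N,\ |y-\alpha x|\big)\ge N^{-1/2-o(1)}.\]
\end{Definition}

\noindent A set that is regular for $\alpha$ is also regular for $1/\alpha$, since the two norms concerned are comparable after swapping $x$ and $y$.

\begin{Lemma}\label{regular}
Every irrational $\alpha>0$ has a regular set, and if $\alpha$ is algebraic then $\mathbb N$ is regular. For $N$ in a regular set, uniformly for $\delta>0$, $\omega\ge N^{-1/2}$ and $\beta\in\R$,
\begin{align}
\#\{(x,y)\in\Z^2\setminus\{\mathbf 0\}:|x|\le\delta N,\ |y-\alpha x|\le\delta\}&\lesssim\delta^2N,\label{box}\\
\#\{(x,y)\in\Z^2:|x|\le 2CN,\ |y-\alpha x-\beta|\le\omega\}&\lesssim\omega N.\label{strip}
\end{align}
\end{Lemma}

\begin{proof}
Let $a/q$ be a convergent to $\alpha$ and let $N=q^2$. A non-zero pair $(x,y)$ with $xa=yq$ has $|x|/N\ge1/q$. Any other non-zero pair satisfies $1\le|xa-yq|\le|x|/q+q|y-\alpha x|$. So the minimum in the definition is at least $1/(2q)$. If $\alpha$ is algebraic and $N$ is arbitrary, Roth's theorem gives $|y-\alpha x|\ge N^{-1/2-o(1)}$ for all non-zero pairs with $|x|\le N^{1/2}$, which suffices.

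If $\sigma$ is the minimum in the definition, the points $(x/N,y-\alpha x)$ are $\sigma$-separated. A rectangle with sides $\delta_1,\delta_2$ therefore contains $O((1+\delta_1/\sigma)(1+\delta_2/\sigma))$ of them. This gives both estimates, since the set in \eqref{box} is empty when $\delta<\sigma$.
\end{proof}

\begin{Lemma}[Errors and short vectors]\label{lattice}
Let $\Gamma\subset\R^r$ be a lattice of full rank, let $B\subset[-C,C]^r$ be a box, and let $H\ge1$. Then
\[\#(\Gamma\cap B)-\frac{\operatorname{vol}B}{\operatorname{covol}\Gamma}\ll_{r,C}H^{r-1}\,\#\big(\Gamma\cap[-1/H,1/H]^r\big).\]
\end{Lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of $\Gamma$, and take a reduced basis $\mathbf v_1,\dots,\mathbf v_r$, so that $\|\sum x_i\mathbf v_i\|_\infty\asymp\max_i|x_i|\lambda_i$ for all real $x_i$. In these coordinates $B$ is a convex set on which $x_i\ll1/\lambda_i$. By Davenport's lemma \cite{Da}, the number of integer points in a bounded convex set differs from its volume by $O(1+V)$, where $V$ is the largest volume of a projection onto a proper coordinate subspace. The error is thus $\ll\max_{0\le i<r}(\lambda_1\cdots\lambda_i)^{-1}$. On the other hand, for small $c>0$ the integer combinations of $\mathbf v_1,\dots,\mathbf v_i$ with $|x_j|\le c/(H\lambda_j)$ lie in $[-1/H,1/H]^r$, and there are $\gg H^{-i}(\lambda_1\cdots\lambda_i)^{-1}$ of them.
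\end{proof}

\begin{Lemma}[Type I sums]\label{typeI}
Let $\bt\in(0,\infty)^\ell$, and let $H$ be a fixed positive power of $N$ such that
\begin{equation}\label{hyp}
\#\{x\in\Z:|x|\le N/H,\ \|x\bt\|\le1/H\}\lesssim NH^{-\ell-1}.
\end{equation}
Then, with the supremum taken over all ranges $I$,
\[\sum_{m|\bd|\ll NH^{-\ell-1}}\ \sup_I\Big|\sum_{x\in I,\ m\mid x}\Delta_\bd(x)\Big|\lesssim N/H.\]
\end{Lemma}

\begin{proof}
Apply Lemma \ref{lattice} to the lattice $\{(x/N,\by-x\bt):m\mid x,\ d_j\mid y_j\}$ and the box $N^{-1}I\times\prod J_j$. The inner sum is then $O(H^\ell)$ times the number of lattice points in $[-1/H,1/H]^{\ell+1}$. Now sum over $m$ and $\bd$. The origin is counted $\lesssim NH^{-\ell-1}$ times. For any other point, all of $x,y_1,\dots,y_\ell$ are non-zero, so the point is counted $\lesssim1$ times. There are $\lesssim NH^{-\ell-1}$ such points by \eqref{hyp}.
\end{proof}

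\part{Levels of distribution}

\section{The bilinear estimate}\label{secbilinear}

In this section and the next, $N$ runs through a regular set for $\alpha$.

\begin{Proposition}[Type II sums]\label{typeII}
Let $R,S\ge1$, with $R\le MN^{-\eta}$. Suppose that either
\[\text{\rm(A)}\quad MS\le N^{1/2-\eta},\qquad\text{or}\qquad\text{\rm(B)}\quad S=1\text{ and }M\le CN^{1/2}.\]
Then, for every range $I$ and window $J$,
\begin{equation}\label{bilinear}
\sum_{\substack{m\sim M\\ mn\in I}}\sum_{r\le R}\sum_{s\le S}a_mb_nu_rv_s\,\Delta_{rs}(mn)\lesssim N^{1-\eta/24}.
\end{equation}
\end{Proposition}

The proof occupies the rest of the section. A dyadic decomposition only decreases $R$ and $S$, so we may assume that $r\sim R$ and $s\sim S$. All sums over $r,s,s'$ below are restricted in this way. Put
\[K=N^{\eta/2},\quad\omega=K^{-1/12},\quad\Omega=\frac{M^2}{K},\quad T=\frac N{MR},\quad\rho=\frac RM,\quad\xi=\frac{MS}{N^{1/2}}.\]
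The required bound is $\omega N$. We have $\xi\le K^{-2}$ in case (A) and $\xi\ll1$ in case (B). In both cases
\begin{equation}\label{params}
\rho\le K^{-2},\qquad M\ge K^2,\qquad MR/\Omega\le1/K,\qquad T/S^2=1/(\rho\xi^2)\gg K^2.
\end{equation}

\subsection*{Passing to an integral}
For real $t$ let
\[\cY(t)=\{(m,y)\in\Z^2:m\sim M,\ 0\le t-y/m<1/\Omega\}.\]
Note that
\begin{equation}\label{shift}
\cY(t+j)=\{(m,y+jm):(m,y)\in\cY(t)\}\qquad(j\in\Z).
\end{equation}
Partition $[M,2M)$ into $O(1/\omega)$ intervals $\mathcal M$ of length at most $\omega M$. For one of these, with left endpoint $M_0$, define
\begin{gather*}
f(t)=\sum_{n:\,M_0n\in I}\sum_rb_nu_r\,1_J\big(M_0(rt-\alpha n)\big),\\
g_s(t)=\sum_{\substack{(m,y)\in\cY(t)\\ m\in\mathcal M,\ s\mid y}}a_m-\frac1{s\Omega}\sum_{m\in\mathcal M}ma_m,\qquad g=\sum_sv_sg_s.
\end{gather*}
Then $f$ is supported on $t\asymp T$, while $g_s$ has period $s$ and mean zero. Moreover $\Omega\int fg$ equals
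\[\sum_{\substack{m\in\mathcal M\\ M_0n\in I}}\sum_{r,s}a_mb_nu_rv_s\Big(\sum_{y:\,s\mid y}\Omega\int_{y/m}^{y/m+1/\Omega}1_J\big(M_0(rt-\alpha n)\big)\,dt-\frac m{M_0}\cdot\frac{|J|}{rs}\Big).\]
We compare the bracket with $\Delta_{rs}(mn)=\sum_{s\mid y}1_J(ry-\alpha mn)-|J|/(rs)$. In the integral,
\[M_0(rt-\alpha n)=(1+O(\omega))(ry-\alpha mn)+O(MR/\Omega).\]
So the terms indexed by $y$ agree unless $ry-\alpha mn$ lies within $O(\omega)$ of an endpoint of $J$. By \eqref{strip} there are $\lesssim\omega N$ such pairs $(mn,ry)$, and each arises from $\lesssim1$ quadruples $(m,n,r,s)$, all the intervals $\mathcal M$ being taken together. Replacing $m/M_0$ by $1$, and the condition $M_0n\in I$ by $mn\in I$, also costs $\lesssim\omega N$ in total, by \eqref{trivial}. It therefore suffices to prove, for each $\mathcal M$, that
\begin{equation}\label{goal}
\Omega\int|fg|\lesssim\omega^2N=NK^{-1/6}.
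\end{equation}

\subsection*{Two periods}
Fix a Schwartz function $W\ge0$, with $\widehat W$ supported in $[-1,1]$, which is at least $1$ on a sufficiently large fixed interval about the origin. Write
\[\av\phi=\frac1T\int_\R W(t/T)\phi(t)\,dt,\qquad F(t)=\sum_r\sum_{n\in\Z}W\big(M(rt-\alpha n)\big).\]
Then $|f|\lesssim F$. Since $\Omega T=N/(K\rho)$, for every measurable set $E$ we have
\begin{equation}\label{majorise}
\Omega\int_E|fg|\lesssim\frac N{K\rho}\av{F|g|1_E}.
\end{equation}
The function $F$ has period $\alpha$, and Poisson summation in $n$ gives
\[F(t)=\sum_{\kappa\in\Z}F_\kappa\, e(\kappa t/\alpha),\qquad F_\kappa=\frac1{\alpha M}\sum_{r\mid\kappa}\widehat W\Big(\frac\kappa{\alpha Mr}\Big).\]
Hence $F_0\ll\rho$ and $\av F\ll\rho$. For $\kappa\ne0$ we have $F_\kappa\lesssim1/M$, and $F_\kappa=0$ unless $\kappa\ll MR$.

For a natural number $D\le4S^2$, let $F^{(D)}$ be the part of this Fourier series with $\kappa\neq0$ and $\|\kappa D/\alpha\|\le4S^2/T$. Let $\|F^{(D)}\|_2^2$ be the sum of the corresponding $|F_\kappa|^2$.

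\begin{Lemma}[Few frequencies interact]\label{resonance}
If $\phi$ is bounded and measurable with period $D$, then
\begin{equation}\label{res1}
\av{F\phi}=F_0\av\phi+\av{F^{(D)}\phi}.
\end{equation}
Furthermore,
\begin{equation}\label{res2}
\sum_{s,s'}\|F^{(ss')}\|_2^2\lesssim(\rho S\xi)^2.
\end{equation}
\end{Lemma}

\begin{proof}
Folding the integral modulo $D$ and applying Poisson summation, we find that
\[\av{\phi(t)e(\kappa t/\alpha)}=\sum_{\nu\in\Z}\widehat W\Big(T\Big(\frac\nu D-\frac\kappa\alpha\Big)\Big)\frac1D\int_0^D\phi(t)e(\nu t/D)\,dt.\]
This vanishes unless $\|\kappa D/\alpha\|\le D/T$, which proves \eqref{res1}.

Put $\delta=S^2/T=MRS^2/N$. If $(\kappa,s,s')$ contributes to \eqref{res2}, then $y=\kappa ss'$ is non-zero, $y\ll\delta N$, and $y-\alpha x\ll\delta$ for some integer $x\ll\delta N$. By \eqref{box} and the divisor bound there are $\lesssim\delta^2N$ such triples. Finally, $\delta^2N/M^2=(\rho S\xi)^2$.
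\end{proof}

\begin{Lemma}[Mean square]\label{meansquare}
We have $\av{|g|^2}\lesssim K$.
\end{Lemma}

\begin{proof}
Put $L=MS/K\ge1$. For fixed $m$ and $s$, the intervals $[y/m,y/m+1/\Omega)$ with $s\mid y$ form a set of period $s/m$ and density $m/(s\Omega)\ll1/L$. Thus, with convergence in mean square,
\[g(t)=\sum_{m\in\mathcal M}\sum_s\sum_{h\neq0}c(m,s,h)e(hmt/s),\qquad c(m,s,h)\lesssim\min(1/L,1/|h|).\]
Distinct frequencies differ by at least $1/(4S^2)>1/T$, and so they are orthogonal for $\av\cdot$. If $h'm'/s'=hm/s$ then $s'$ is a multiple of $s/\gcd(s,hm)$, and $s'$ determines $h'm'$. So the frequency $hm/s$ occurs $\ll_\varepsilon(N|h|)^\varepsilon\gcd(s,hm)$ times. Since $\sum_s\gcd(s,hm)\ll_\varepsilon S(N|h|)^\varepsilon$, Cauchy--Schwarz gives
\[\av{|g|^2}\ll_\varepsilon MS\sum_{h\ne0}(N|h|)^{3\varepsilon}\min(1/L,1/|h|)^2.\]
As $\varepsilon>0$ is arbitrary, $\av{|g|^2}\lesssim MS/L=K$.
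\end{proof}

This is enough for case (B). There $|g|$ has period $1$, so the two lemmas give
\[\av{F|g|}\ll\big(\rho+\|F^{(1)}\|_2\big)\av{|g|^2}^{1/2}\lesssim\rho K^{1/2},\]
and \eqref{goal} follows from \eqref{majorise}. From now on we assume (A).

\subsection*{Major arcs}
Let $b(t)$ be the least denominator of a fraction within $1/\Omega$ of $t$. It has period $1$. We claim that
\begin{equation}\label{Ybound}
\gcd(m,y)\le\frac{2M}{b(t)}\quad\text{for }(m,y)\in\cY(t),\qquad\text{and}\qquad\#\cY(t)\ll K+\frac M{b(t)}.
\end{equation}
The first bound is immediate. The set $\cY(t)$ lies in a triangle of area $2K$ with a vertex at the origin. If its points are not all proportional, Pick's theorem, applied to the convex hull of these points and the origin, gives $\#\cY(t)\ll K$. If they are all proportional, the first bound gives $\#\cY(t)\le2M/b(t)$. This proves the claim.

Let $\mathfrak M=\{t:b(t)\le MK^{-2/3}\}$. For $t\asymp T$ the points of $\cY(t)$ have $0<y\ll N$, so $g(t)\lesssim K+M/b(t)$ by \eqref{Ybound} and the divisor bound. As $1/\Omega\le1/(MR)$, we obtain
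\[\Omega\int_{\mathfrak M}|fg|\lesssim\sum_{b\le MK^{-2/3}}\Big(K+\frac Mb\Big)\#\Big\{(n,r,a):n\asymp\frac NM,\ \frac ab-\frac{\alpha n}r\ll\frac1{MR}\Big\}.\]
When $b\sim B$, the integers $x=nb$ and $y=ar$ are non-zero, with $x\ll NB/M$ and $y-\alpha x\ll B/M$. By \eqref{box} and the divisor bound there are $\lesssim N(B/M)^2$ such quadruples $(n,r,a,b)$. Summing over dyadic $B$ gives
\begin{equation}\label{major}
\Omega\int_{\mathfrak M}|fg|\lesssim N\big(K\cdot K^{-4/3}+K^{-2/3}\big)\ll NK^{-1/3}.
\end{equation}

\subsection*{Minor arcs}
Let $\chi$ be the indicator function of $\R\setminus\mathfrak M$. If $\chi(t)=1$ then $\#\cY(t)\ll K$, and every $(m,y)\in\cY(t)$ has $\gcd(m,y)<2K^{2/3}$. In particular $y\neq0$, because $m\ge K^2$. Define
\[G_s(t)=\chi(t)\big(\#\{(m,y)\in\cY(t):s\mid y\}+K/S\big).\]
This function has period $s$, and $\chi|g_s|\lesssim G_s$. We also put
\[\Psi(u)=\sup_t\sum_s\sum_{j\bmod s}G_s(t+j)G_s(t+j+u).\]

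\begin{Lemma}[Non-concentration]\label{noncon}
For every $\varepsilon>0$ the following hold.
\begin{enumerate}
\item $\displaystyle\sum_{\gcd(s,s')>4K}G_s(t)G_{s'}(t)\ll_\varepsilon(N+|t|)^\varepsilon K^{5/3}$ for all $t$.
\item $\Psi(0)\ll SK^{8/3}$.
\item $\Psi(u)\ll_\varepsilon(N+|u|)^\varepsilon K^{8/3}$ whenever $|u|\ge\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $\chi=1$ at all the points concerned.

(1) Two points $(m,y),(m',y')\in\cY(t)$ satisfy $|ym'-y'm|<4M^2/\Omega=4K$. If $s\mid y$, $s'\mid y'$ and $\gcd(s,s')>4K$, this determinant must vanish. Each of the $O(K)$ points of $\cY(t)$ is proportional to at most $2K^{2/3}$ points of $\cY(t)$, and the divisor bound controls the choice of $s$ and $s'$. This accounts for the stated bound. For each $s$ there are $\lesssim S/K$ values of $s'$ with $\gcd(s,s')>4K$. So the terms involving at least one factor $K/S$ contribute only $O_\varepsilon((N+|t|)^\varepsilon K)$.

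(2) We use \eqref{shift}. If the congruence $y+jm\equiv0\pmod s$ is soluble, it has $\gcd(m,s)$ solutions $j\bmod s$, and $\gcd(m,s)$ divides $y$. So it has at most $2K^{2/3}$ solutions. Hence
\begin{equation}\label{onesum}
\sum_{j\bmod s}G_s(t+j)\ll K^{5/3},
\end{equation}
and (2) follows since $G_s\ll K$.

(3) By \eqref{onesum}, the terms involving a factor $K/S$ contribute $O(K^{8/3})$. For the other terms, choose $(m_1,y_1)\in\cY(t)$ and $(m_2,y_2)\in\cY(t+u)$ in one of $O(K^2)$ ways. If $s$ divides both $y_1+jm_1$ and $y_2+jm_2$, then it divides
\[m_1y_2-m_2y_1=m_1m_2\big(u+O(1/\Omega)\big),\]
which is a non-zero integer. There are therefore $O_\varepsilon((N+|u|)^\varepsilon)$ choices for $s$, and then $O(K^{2/3})$ choices for $j$.
\end{proof}

Expand $\av{F\chi|g|^2}$ as a sum over $s$ and $s'$, and let $\sum^*$ denote summation over the pairs with $\gcd(s,s')\le4K$. For these pairs we apply \eqref{res1} to $\chi g_s\overline{g_{s'}}$, which has period $ss'$. The other pairs contribute $\lesssim\rho K^{5/3}$ both to $\av{F\chi|g|^2}$ and to $F_0\av{\chi|g|^2}$. This follows from Lemma \ref{noncon}(1) and the rapid decay of $W$, because $F$ is non-negative and periodic with mean $O(\rho)$. Using Lemma \ref{meansquare} to bound $F_0\av{\chi|g|^2}$, we obtain
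\begin{equation}\label{disp}
\av{F\chi|g|^2}\lesssim\rho K^{5/3}+\mathcal R,\qquad\mathcal R={\sum_{s,s'}}^*\av{|F^{(ss')}|G_sG_{s'}}.
\end{equation}

We now fold the integral in $\mathcal R$ modulo $\alpha$, the period of $F^{(ss')}$. Cauchy--Schwarz and \eqref{res2} give $\mathcal R\lesssim\rho S\xi\,\mathcal E^{1/2}$, where
\[\mathcal E={\sum_{s,s'}}^*\int_0^\alpha\Big(\frac1T\sum_{w\in\Z}W\Big(\frac{t+\alpha w}T\Big)(G_sG_{s'})(t+\alpha w)\Big)^2dt.\]
Put $H_{s,w}(t)=G_s(t)G_s(t+\alpha w)$. Expanding the square and unfolding,
\[\mathcal E=\frac1{T^2}\sum_{w\in\Z}{\sum_{s,s'}}^*\int_\R W\Big(\frac tT\Big)W\Big(\frac{t+\alpha w}T\Big)H_{s,w}(t)H_{s',w}(t)\,dt.\]
The product of the two factors $W$ is $\ll(1+|t|/T)^{-2}(1+|w|/T)^{-2}$. The function $H_{s,w}H_{s',w}$ is non-negative and has period $[s,s']$, where $S^2/(4K)\le[s,s']\le T$. A residue class modulo $[s,s']$ is determined by its reductions modulo $s$ and $s'$. So the mean value of this function is at most
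\[\frac{4K}{S^2}\int_0^1\Big(\sum_{j\bmod s}H_{s,w}(t+j)\Big)\Big(\sum_{j\bmod s'}H_{s',w}(t+j)\Big)dt.\]
Summed over $s$ and $s'$, this is at most $4KS^{-2}\Psi(\alpha w)^2$. By Lemma \ref{noncon} and \eqref{params},
\[\mathcal E\ll\frac K{S^2T}\sum_{w\in\Z}\frac{\Psi(\alpha w)^2}{(1+|w|/T)^2}\lesssim\frac{K^{19/3}}{S^2}\Big(\frac{S^2}T+1\Big)\ll\frac{K^{19/3}}{S^2}.\]
Hence $\mathcal R\lesssim\rho\xi K^{19/6}\le\rho K^{7/6}$. Returning to \eqref{disp}, we conclude that
\[\av{F\chi|g|}\le\av F^{1/2}\av{F\chi|g|^2}^{1/2}\lesssim\rho K^{5/6}.\]
By \eqref{majorise} the minor arcs contribute $\lesssim NK^{-1/6}$ to \eqref{goal}. Together with \eqref{major}, this proves Proposition \ref{typeII}. \qed

\section{Level one half}\label{sechalf}

Let $P,Q\ge1$ satisfy $PQ\le N^{1/2-2\eta}$, let $|\gamma_q|\le1$, and let $\lambda$ be well-factorable of level $Q$. Let $\mathcal D$ be either $\mathbb N$ or the set of divisors of $\Pi(z)$, for any $z$. Define
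\[\Xi(x)=\sum_{q\le P}\gamma_q\sum_{d\in\mathcal D}\lambda(d)\Delta_{qd}(x).\]

\begin{Lemma}\label{factor}
If $PN^\eta\le M\le CN^{1/2}$ and $I$ is a range, then
\[\sum_{m\sim M,\ mn\in I}a_mb_n\,\Xi(mn)\lesssim N^{1-\eta/48}.\]
\end{Lemma}

\begin{proof}
If $M>N^{1/2-\eta}$, apply case (B) of Proposition \ref{typeII} with $r=qd$. Otherwise put $Q_1=\min(Q,MN^{-\eta}/P)$ and $Q_2=Q/Q_1$. Both are at least $1$, and
\[PQ_1\le MN^{-\eta},\qquad MQ_2\le\max(M,PQN^\eta)\le N^{1/2-\eta}.\]
Factor $\lambda$ accordingly, writing $d=d_1d_2$. If $\mathcal D=\mathbb N$, case (A) applies with $r=qd_1$ and $s=d_2$.

For the other choice of $\mathcal D$ we insert the identity
\[1_{d_1d_2\mid\Pi(z)}=1_{d_1\mid\Pi(z)}1_{d_2\mid\Pi(z)}\sum_{c\mid d_1,\ c\mid d_2}\mu(c).\]
Each $c\le N^{\eta/48}$ contributes $\lesssim N^{1-\eta/24}$, by case (A). In the remaining terms the modulus is divisible by the square of some $c>N^{\eta/48}$. Only $O(N^{1-\eta/48})$ non-zero integers $y\ll N$ have such a divisor, and the reciprocals of such moduli sum to $\lesssim N^{-\eta/48}$. By the divisor bound these terms contribute $\lesssim N^{1-\eta/48}$.
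\end{proof}

\begin{Theorem}\label{bv}
If in addition $P\le N^{1/3-\eta}$, then
\[\sum_{N<p\le2N}(\log p)\,\Xi(p)\ll N^{1-\eta/50}.\]
\end{Theorem}

\begin{proof}
By \eqref{trivial}, higher prime powers contribute $\lesssim N^{1/2}$, so we may use the von Mangoldt function. With $U=N^{1/3}$, Vaughan's identity \cite[Chapter 13]{IK} states that on $(N,2N]$
\[\Lambda=\mu_{\le U}*\log-(\mu_{\le U}*\Lambda_{\le U})*1+\Lambda_{>U}*(\mu_{>U}*1).\]
Split the middle term according to whether the variable in the bracket exceeds $U$. This variable is at most $U^2$, so its cofactor always exceeds $U$. We obtain sums over $x=mn$ of two kinds.

In the first kind, $m\le U$ and $n$ has weight $1$ or $\log n$. By \eqref{box}, Lemma \ref{typeI} applies with $\ell=1$ and $H=N^{1/12}$. After partial summation it bounds these sums by $N^{11/12+o(1)}$.

In the second kind, both $m$ and $n$ exceed $U$. Split each dyadically, starting from $U$, and name the variables so that $m$ has the smaller dyadic size $M$. Then $N^{1/3}\le M\le(2N)^{1/2}$, and Lemma \ref{factor} applies.
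\end{proof}

\noindent Theorem \ref{bvsimple} is the case $P=1$, $\mathcal D=\mathbb N$, $J=(\beta-1,\beta]$, combined with Lemma \ref{regular}.

\section{Level one third in every dimension}\label{secmany}

Let $k\ge2$, and let $\ba\in(0,\infty)^k$ have finite uniform type, with $A$ and $X$ as in Definition \ref{type}. In this section
\[N=X^{3A},\qquad H=N^{\eta/(20kA)},\qquad\ell=k-1,\qquad\bt=(\alpha_j/\alpha_i)_{j\ne i},\]
where $i$ is any fixed index.

\begin{Lemma}\label{bohr}
The estimate \eqref{hyp} holds. Moreover, if $N^{1/7}\le M\le N^{1/2}$, then
\[\#\{(m,m',n):m,m'\sim M,\ |n|\le N/(MH),\ \|mn\bt\|,\|m'n\bt\|\le1/H\}\ll MNH^{-2\ell-1}.\]
\end{Lemma}

\begin{proof}
Using Fej\'er kernels, majorise the condition $\|\mathbf z\|\le1/H$ by a trigonometric polynomial with frequencies $\|\bh\|_\infty\le H$ and coefficients $O(H^{-\ell})$. In both counts the zero frequency gives the stated bound. For $\bh\ne\mathbf 0$, Definition \ref{type} shows that, for a small constant $c>0$,
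\[\|q\,\bh\cdot\bt\|\gg X^{-A}=N^{-1/3}\qquad(1\le q\le cX/H).\]
Taking $q=1$, the non-zero frequencies contribute $O(N^{1/3})$ to \eqref{hyp}, which is acceptable.

For the second count, consider a pair of frequencies $(\bh,\bh')$ with, say, $\bh\ne\mathbf 0$. By Dirichlet's theorem there are coprime $a,q$ with $q\le N^{1/2}$ and $|q\,\bh\cdot\bt-a|\le N^{-1/2}$. The bound above forces $q\gg X/H$. Summing the geometric series in $n$, and then summing over $m$ in blocks of length $q$, we obtain for each $m'$
\[\sum_{m\sim M}\min\Big(\frac NM,\frac1{\|m\,\bh\cdot\bt+m'\,\bh'\cdot\bt\|}\Big)\ll\Big(\frac Mq+1\Big)\Big(\frac NM+q\log N\Big)\lesssim N\Big(\frac HX+N^{-1/7}\Big).\]
The non-zero frequencies thus contribute $\lesssim MN(H/X+N^{-1/7})$. This is acceptable because $H^{2k}\le N^{1/(10A)}$.
\end{proof}

\begin{Proposition}\label{third}
For every range $I$ and all windows $J_j$,
\[\sum_{|\bd|\le N^{1/3-\eta}}\Big|\sum_{p\in I}(\log p)\Delta_\bd(p)\Big|\lesssim NH^{-1/2}.\]
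\end{Proposition}

\begin{proof}
Replace the absolute values by signs $\gamma_\bd$, and the primes by $\Lambda$. Heath-Brown's identity \cite[Chapter 13]{IK} expresses $\Lambda$ on $[1,CN]$ as a linear combination of the convolutions $\mu_{\le Z}^{*j}*1^{*(j-1)}*\log$, where $1\le j\le3$ and $Z=(CN)^{1/3}$. Split all the variables dyadically. If a variable with weight $1$ or $\log$ has size at least $N^{1/3}$, then the product $m$ of the others is $O(N^{2/3})$. Since $H^k\le N^\eta$, Lemma \ref{typeI} and partial summation bound such a piece by $N^{1+o(1)}/H$.

In any other piece the largest variable has size $M$ with $N^{1/6}\ll M\ll N^{1/3}$, and we must estimate
\[\mathcal B=\sum_{m\sim M,\ mn\in I}a_mb_n\sum_\bd\gamma_\bd\Delta_\bd(mn).\]
By Cauchy--Schwarz in $n$,
\[|\mathcal B|^2\lesssim\frac NM\sum_{m,m'\sim M}\sum_{\bd,\bd'}\Big|\sum_{n:\,mn,m'n\in I}\Delta_\bd(mn)\Delta_{\bd'}(m'n)\Big|.\]
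It suffices to show that the sum over $m,m',\bd,\bd'$ is $\lesssim MN/H$. The innermost summand equals
\[\big(A_\bd(mn)A_{\bd'}(m'n)-\varrho_\bd\varrho_{\bd'}\big)-\varrho_{\bd'}\Delta_\bd(mn)-\varrho_\bd\Delta_{\bd'}(m'n).\]
Since $\sum_\bd\varrho_\bd\lesssim1$, the last two terms are handled by Lemma \ref{typeI}. For the first term we apply Lemma \ref{lattice} to the lattice
\[\{(nM/N,\ \by-mn\bt,\ \by'-m'n\bt):n\in\Z,\ d_j\mid y_j,\ d'_j\mid y'_j\}\subset\R^{2\ell+1}.\]
The sum over $n$ is $O(H^{2\ell})$ times the number of lattice points in $[-1/H,1/H]^{2\ell+1}$. After summing over $m,m',\bd,\bd'$, the origin contributes $\lesssim H^{2\ell}M^2N^{2/3-2\eta}\ll MN/H$. For any other point, $n$ and all the $y_j,y_j'$ are non-zero, so each triple $(m,m',n)$ is counted $\lesssim1$ times. By Lemma \ref{bohr} these points contribute $\lesssim H^{2\ell}MNH^{-2\ell-1}=MN/H$.
\end{proof}

\part{Final deductions}

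\section{Chen's sieve}\label{secchen}

In this section we prove Theorem \ref{chen}. The argument is Chen's \cite{Ch}, with essentially the parameters used in \cite[Chapter 10]{Na}. For a sequence $a$, let $\mathcal S(a,z)$ be the sum of $a(y)$ over $y$ coprime to $\Pi(z)$. We use Iwaniec's form of the linear sieve \cite{Iw}; see also \cite[Theorems 12.19 and 12.20]{FI}. For the density $1/d$, after an application of Mertens' theorem, it reads as follows.

\begin{Lemma}[Linear sieve]\label{sieve}
Let $Q$ be large in terms of $\eta$, and let $z=Q^{1/u}$ with $2\le u\le4$. There are $O_\eta(1)$ well-factorable functions $\lambda_l^\pm$ of level $Q$, depending only on $\eta$, $Q$ and $z$, with the following property. If $a:\mathbb N\to[0,\infty)$ has finite support, $Y\ge0$, and $r(d)=\sum_{d\mid y}a(y)-Y/d$, then
\[\mathcal S(a,z)\ge\frac{(2\log(u-1)-\eta)Y}{\log Q}-\sum_l\sum_{d\mid\Pi(z)}\lambda^-_l(d)r(d),\]
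and, if $u\le3$,
\[\mathcal S(a,z)\le\frac{(2+\eta)Y}{\log Q}+\sum_l\sum_{d\mid\Pi(z)}\lambda^+_l(d)r(d).\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{chen}]
Let $\eta$ be a small absolute constant and let $\tau=\eta/100$. In this proof the constants in $O(\eta)$ are absolute. Let $N$ be a large element of a regular set for $\alpha$, as supplied by Lemma \ref{regular}. Put $z=N^{1/8}$, $w=N^{1/3-\eta}$, $D=N^{1/2-2\eta}$, and
\[a(y)=\sum_{N<p\le2N}(\log p)1_J(y-\alpha p),\qquad Y=|J|\sum_{N<p\le2N}\log p=(1+o(1))|J|N.\]
The remainder terms for this sequence are $r(d)=\sum_{N<p\le 2N}(\log p)\Delta_d(p)$. The sequence is supported on $I=[\alpha N-C,2\alpha N+C]$, and $a(y)\ll\log N$. Errors of size $N^{1-\eta/50+o(1)}$ are $o(Y/\log N)$, because $|J|\ge N^{-\tau}$.

Counting ordered triples of primes, let
\[c(y)=\tfrac14\#\{y=p_1p_2p_3:z\le p_1<w\le p_2,p_3\}+\#\{y=p_1p_2p_3:w\le p_1,p_2,p_3\}.\]
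For squarefree $y\in I$ coprime to $\Pi(z)$ we have
\[1_{y=P_2}\ge1-\tfrac12\#\{q\text{ prime}:q\mid y,\ z\le q<w\}-c(y).\]
Indeed, suppose that $y$ has at least three prime factors, at most one of which is below $w$. As $zw^3>y$, it has exactly three. Then $c(y)=\frac12$ if one of them is below $w$, and $c(y)\ge1$ otherwise. All other cases are immediate. Only $O(N/z)$ elements of $I$ coprime to $\Pi(z)$ fail to be squarefree. Writing $a_q(y)=a(qy)$, we deduce that
\begin{equation}\label{weights}
\sum_{y=P_2}a(y)\ge\mathcal S(a,z)-\frac12\sum_{\substack{z\le q<w\\ q\text{ prime}}}\mathcal S(a_q,z)-\sum_yc(y)a(y)-O(N^{7/8}\log N).
\end{equation}

\textbf{First term.} Apply Lemma \ref{sieve} with $Q=D$ and $u=4-16\eta$, and bound the remainder by Theorem \ref{bv} with $P=1$. This gives
\[\mathcal S(a,z)\ge(4\log3-O(\eta))\frac Y{\log N}.\]

\textbf{Second term.} Split the primes $q$ into intervals $(P/2,P]$ with $z\le P\le w$. On such an interval take $Q=D/P$. Since $Q^{1/3}\le z$, we have $\mathcal S(a_q,z)\le\mathcal S(a_q,Q^{1/3})$, and we apply the upper bound with $u=3$ and with $Y/q$ in place of $Y$. The remainder terms are $r(qd)$, and the weights $\lambda_l^+$ are the same for all $q$ in the interval. So Theorem \ref{bv} bounds their total contribution. By Mertens' theorem,
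\[\sum_q\mathcal S(a_q,z)\le\Big(2\int_{1/8}^{1/3}\frac{du}{u(1/2-u)}+O(\eta)\Big)\frac Y{\log N}=(4\log6+O(\eta))\frac Y{\log N}.\]

\textbf{Third term.} We exchange the roles of the two variables. Let
\[a'(x)=\sum_{y\in I}c(y)1_J(y-\alpha x),\qquad Y'=\frac{|J|}\alpha\sum_{y\in I}c(y),\]
so that $\sum_yc(y)a(y)\le(\log2N)\,\mathcal S(a',D^{1/3})$. The remainder terms for $a'$ are $\sum_{y\in I}c(y)\Delta'_d(y)$, where $\Delta'$ is formed with the slope $1/\alpha$ and the window $-J/\alpha$. In the definition of $c$, split $p_2$ and $p_3$ dyadically, starting from $w$. Let $m$ be the one with the smaller dyadic size $M$, and let $n$ be the product of the other two primes. Then $w\le M\ll N^{1/2}$. Our set of $N$ is also regular for $1/\alpha$, so Lemma \ref{factor} with $P=1$ shows that the remainder in Lemma \ref{sieve}, at level $D$, is $\lesssim N^{1-\eta/48}$.

By the prime number theorem,
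\[\sum_{y\in I}c(y)=\frac{\alpha N}{\log N}\Big(\frac14\int_{1/8}^{1/3}\int_{1/3}^{2/3-u}\frac{dv\,du}{uv(1-u-v)}+O(\eta)\Big)=\frac{\alpha N}{\log N}\Big(\frac{c_0}2+O(\eta)\Big),\]
where, as in \cite[Chapter 10]{Na},
\[c_0=\int_{1/8}^{1/3}\frac{\log(2-3u)}{u(1-u)}\,du=0.363\ldots.\]
Hence $\sum_yc(y)a(y)\le(2c_0+O(\eta))Y/\log N$.

Inserting the three estimates into \eqref{weights} gives
\[\sum_{y=P_2}a(y)\ge\big(2\log\tfrac32-2c_0-O(\eta)\big)\frac{|J|N}{\log N}.\]
We have $2\log\frac32-2c_0>0.082$, and each pair $(p,y)$ has weight at most $\log2N$. The theorem follows on taking $\eta$ small enough.
\end{proof}

\section{The Maynard--Tao sieve}\label{secmaynard}

It remains to prove Theorem \ref{maynard}. We use the weights of Maynard \cite{Ma} and Tao, in the smooth form of \cite{Po}. For a non-zero $F\in L^2(\R^k)$ supported on the simplex $\{t_i\ge0,\ \sum t_i\le1\}$, put
\[\mathcal I(F)=\int F^2,\qquad\mathcal J_i(F)=\int\Big(\int F\,dt_i\Big)^2\prod_{j\ne i}dt_j,\qquad M_k=\sup_F\frac{\sum_i\mathcal J_i(F)}{\mathcal I(F)}.\]
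It is shown in \cite{Po} that $M_{5511}>6$ and that $M_k\ge\log k-O(1)$. So it suffices to prove the theorem for any $k$ with $M_k>6m$. We also need the standard formula
\begin{equation}\label{selberg}
\sum_{d,d'}\frac{\mu(d)\mu(d')}{[d,d']}\phi\Big(\frac{\log d}{\log R}\Big)\psi\Big(\frac{\log d'}{\log R}\Big)=\frac1{\log R}\Big(\int_0^\infty\phi'\psi'+o(1)\Big)\qquad(R\to\infty),
\end{equation}
valid for real smooth compactly supported $\phi$ and $\psi$. The case $\phi=\psi$ is in \cite[Appendix D]{GT}, and the general case follows by polarisation.

\begin{proof}[Proof of Theorem \ref{maynard}]
Choose $F$ and $\eta$ with
\begin{equation}\label{ratio}
\Big(\frac16-\frac\eta2\Big)\sum_i\mathcal J_i(F)>m\,\mathcal I(F).
\end{equation}
By $L^2$ approximation we may take $F$ to be a finite linear combination of products of smooth one-variable functions, each product being supported in the simplex. For $\mathbf t\in[0,\infty)^k$ let $f(\mathbf t)$ be the integral of $F$ over $\prod_i[t_i,\infty)$. Then $f$ vanishes when $\sum t_i>1$, and on $[0,\infty)^k$ it is a finite linear combination of products of smooth compactly supported functions of one variable.

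Take $N$ and $H$ as in Section \ref{secmany}, let $R=N^{1/6-\eta/2}$, and define
\[\nu(\bn)=\Big(\sum_{d_1\mid n_1,\dots,d_k\mid n_k}\mu(d_1)\cdots\mu(d_k)f\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\Big)^2.\]
Let $\varepsilon=(2N)^{-\tau}$, with $\tau>0$ so small that $\varepsilon^k\ge H^{-1/4}$. For a function $\Phi$ on $\Z^k$ put
\[\Sigma(\Phi)=\int_N^{2N}\sum_{\substack{\bn\in\Z^k\\ |n_j-\alpha_jt-\beta_j|\le\varepsilon\ \forall j}}\Phi(\bn)\,dt.\]

Fix an index $i$, write $x=n_i$, and substitute $u=x-\alpha_it-\beta_i$. With $\theta_j=\alpha_j/\alpha_i$ we obtain
\[\Sigma(\Phi)=\frac1{\alpha_i}\int_{-\varepsilon}^\varepsilon\ \sum_{x\in I_u}\ \sum_{\substack{\bn:\ n_i=x\\ n_j-\theta_jx\in J_{j,u}\ (j\ne i)}}\Phi(\bn)\,du.\]
Here $I_u=[\alpha_iN,2\alpha_iN]+\beta_i+u$ is a range, and $J_{j,u}=[-\varepsilon,\varepsilon]+\beta_j-\theta_j(\beta_i+u)$ is a window.

Expanding the square in $\nu$ produces the conditions $[d_j,d'_j]\mid n_j$. The product of these moduli is at most $R^2=N^{1/3-\eta}$, and each vector of moduli arises $\lesssim1$ times. Lemma \ref{typeI} applies by Lemma \ref{bohr}, and it allows us to replace the $\Sigma$ of each such condition by $(2\varepsilon)^kN/\prod_j[d_j,d'_j]$, with total error $\lesssim N/H$. The resulting sum is a linear combination of products of the sums \eqref{selberg}. Since $\partial_1\cdots\partial_kf=\pm F$, we find that
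\[\Sigma(\nu)=\frac{(2\varepsilon)^kN}{(\log R)^k}\big(\mathcal I(F)+o(1)\big).\]

Next let $\vartheta_i(\bn)$ equal $\log n_i$ if $n_i$ is prime, and zero otherwise. In $\Sigma(\nu\vartheta_i)$ we must have $d_i=d_i'=1$, because $n_i>R$. By Proposition \ref{third}, with total error $\lesssim NH^{-1/2}$, we may replace the number of $(n_j)_{j\ne i}$ by $(2\varepsilon)^{k-1}/\prod_{j\ne i}[d_j,d_j']$. On the hyperplane $t_i=0$ we have $(\prod_{j\ne i}\partial_j)f=\pm\int F\,dt_i$. So the prime number theorem and \eqref{selberg} give
\[\Sigma(\nu\vartheta_i)=\frac{(2\varepsilon)^kN}{(\log R)^{k-1}}\big(\mathcal J_i(F)+o(1)\big).\]

By \eqref{ratio}, it follows that for large $N$
\[\Sigma\Big(\nu\cdot\Big(\sum_i\vartheta_i-m\log(CN)\Big)\Big)>0.\]
We have $\nu\ge0$, and $\vartheta_i\le\log(CN)$ for every $\bn$ that occurs. Hence, for some $t\in[N,2N]$, at least $m+1$ of the numbers $\alpha_it+\beta_i$ lie within $\varepsilon\le t^{-\tau}$ of a prime. This holds for arbitrarily large $N$, so some set $\mathcal S$ of $m+1$ indices occurs for arbitrarily large $t$.
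\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ} R.~C. Baker and L.~Zhao. Gaps between primes in Beatty sequences. arXiv:1411.2989.
\bibitem{Bl} T.~F. Bloom. Erd\H{o}s problems. \texttt{www.erdosproblems.com}.
\bibitem{BFI} E.~Bombieri, J.~B. Friedlander, and H.~Iwaniec. Primes in arithmetic progressions to large moduli. \emph{Acta Math.}, 156:203--251, 1986.
\bibitem{Ch} J.-R. Chen. On the representation of a larger even integer as the sum of a prime and the product of at most two primes. \emph{Sci. Sinica}, 16:157--176, 1973.
\bibitem{CPS} L.~Chua, S.~Park, and G.~D. Smith. Bounded gaps between primes in special sequences. arXiv:1407.1747.
\bibitem{Da} H.~Davenport. On a principle of Lipschitz. \emph{J. London Math. Soc.}, 26:179--183, 1951.
\bibitem{DS} H.~Davenport and W.~M. Schmidt. Approximation to real numbers by algebraic integers. \emph{Acta Arith.}, 15:393--416, 1969.
\bibitem{FI} J.~B. Friedlander and H.~Iwaniec. \emph{Opera de cribro}. Amer. Math. Soc., 2010.
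\bibitem{GT} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math. (2)}, 171:1753--1850, 2010.
\bibitem{GTZ} B.~Green, T.~Tao, and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math. (2)}, 176:1231--1372, 2012.
\bibitem{Ha84} G.~Harman. Diophantine approximation with a prime and an almost-prime. \emph{J. London Math. Soc. (2)}, 29:13--22, 1984.
\bibitem{Ha88} G.~Harman. Metric diophantine approximation with two restricted variables. III. Two prime numbers. \emph{J. Number Theory}, 29:364--375, 1988.
\bibitem{Iw} H.~Iwaniec. A new form of the error term in the linear sieve. \emph{Acta Arith.}, 37:307--320, 1980.
\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.
\bibitem{LP} H.~Li and H.~Pan. Primes in the form $\lfloor\alpha p+\beta\rfloor$. arXiv:0803.1740.
\bibitem{MZ} K.~Matom\"aki and S.~Zuniga-Alterman. Weighted sieves with switching. arXiv:2405.19063.
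\bibitem{Ma} J.~Maynard. Small gaps between primes. \emph{Ann. of Math. (2)}, 181:383--413, 2015.
\bibitem{Na} M.~B. Nathanson. \emph{Additive number theory: the classical bases}. Springer, 1996.
\bibitem{Po} D.~H.~J. Polymath. Variants of the Selberg sieve, and bounded intervals containing many primes. \emph{Res. Math. Sci.}, 1:Art. 12, 2014.
\bibitem{Va} R.~C. Vaughan. Diophantine approximation by prime numbers. III. \emph{Proc. London Math. Soc. (3)}, 33:177--192, 1976.
\bibitem{Wa} A.~Walker. Linear inequalities in primes. arXiv preprint, 2019.
\bibitem{Ya} L.~Yang. Diophantine inequalities involving a prime and an almost-prime. \emph{J. Number Theory}, 170:347--367, 2017.
\bibitem{Zh} Y.~Zhang. Bounded gaps between primes. \emph{Ann. of Math. (2)}, 179:1121--1174, 2014.
\end{thebibliography}
\end{document}
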